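\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[ruled,noend,linesnumbered]{algorithm2e}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}

\setlist[enumerate]{nosep, topsep=1ex}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\newcommand{\tO}{\tilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hd}{\hat{\delta}}

\title{Hardness of Additive Approximate All Pairs Shortest Paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dor, Halperin and Zwick (FOCS 1996) showed that all distances in an unweighted undirected graph can be estimated with additive error $2$ in time $\tO(\min(n^{3/2}m^{1/2},n^{7/3}))$. Every later polynomial improvement of this bound uses fast matrix multiplication. Additive error $1$ is as hard as Boolean matrix multiplication, but for error $2$ or more the only known lower bound was the output size $n^2$, even conditionally and even for combinatorial algorithms.

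We prove superquadratic lower bounds for combinatorial algorithms, assuming the Combinatorial Clique Hypothesis. First, the $+2$ algorithm of Dor, Halperin and Zwick is optimal up to $n^{o(1)}$ factors at every edge density. In particular, $7/3$ is the right exponent for dense graphs. Second, additive error $2k$ requires time $n^{2+1/(2^{k+1}-1)-o(1)}$, so no constant additive error is possible in almost quadratic time. Third, almost quadratic time remains impossible if any multiplicative stretch $\alpha<2$ is allowed together with any additive constant $\beta$. Since a $(2,1)$-approximation takes $\tO(n^2)$ time, stretch $2$ is the exact threshold. Finally, we give an algorithm showing that, for $\beta\ge2$ and $\alpha<2$ bounded away from $1$, the combinatorial exponent of $(\alpha,\beta)$-approximation is $2+2^{-\Theta(\beta/(2-\alpha))}$.
\end{abstract}

\tableofcontents
\newpage

\section{Introduction}
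\label{sec:intro}

The All Pairs Shortest Paths (APSP) problem asks for the distance $\delta(u,v)$ between every two vertices of a graph with $n$ vertices and $m$ edges. Graphs in this paper are undirected and unweighted unless we say otherwise. Breadth-first search solves the problem in $O(mn+n^2)$ time. Seidel \cite{Sei95} solved it in $\tO(n^{\omega})$ time with fast matrix multiplication (FMM), and the exponent $\omega$ is now known to be at most $9/4$ \cite{Ope26}. Algorithms that avoid FMM are called \emph{combinatorial}.

To get closer to the output size $n^2$, one allows errors. An estimate $\hd$ is an $(\alpha,\beta)$-approximation if $\delta(u,v)\le\hd(u,v)\le\alpha\,\delta(u,v)+\beta$ for all $u,v$, and a $(1,\beta)$-approximation is also called a $+\beta$ approximation. Aingworth, Chekuri, Indyk and Motwani \cite{ACIM99} computed a $+2$ approximation combinatorially in $\tO(n^{5/2})$ time. Dor, Halperin and Zwick \cite{DHZ00} improved this to
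\[
\tO\left(\min\left(n^{3/2}m^{1/2},\,n^{7/3}\right)\right).
\]
The exponent $7/3$ was first lowered by Deng, Kirkpatrick, Rong, Vassilevska Williams and Zhong \cite{DKR22}, and then by D\"urr \cite{Dur23} and by Jin, Kirkpatrick, Stawarz and Vassilevska Williams \cite{JKSV26}. All three improvements use FMM. The combinatorial exponent has not moved in thirty years.

\begin{center}
\emph{Is there a combinatorial $+2$ approximation in time $O(n^{7/3-\eps})$?}
\end{center}

Larger errors give faster algorithms. For each $k\ge2$, Dor, Halperin and Zwick compute a $+2k$ approximation combinatorially in time $\tO(n^{2+1/(3k-1)})$. Saha and Ye \cite{SY24} used FMM to improve this exponent for every $k$, and \cite{JKSV26} improved it further for $k=2,3$. All of these exponents are strictly larger than $2$. The known hardness result does not explain this. It says that telling distance $2$ from distance $4$ for all pairs is as hard as Boolean matrix multiplication (BMM) \cite{ACIM99,DHZ00}, and it no longer applies once an error of $2$ is permitted.

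\begin{center}
\emph{Can some constant additive error be achieved in time $n^{2+o(1)}$?}
\end{center}

Stretch $2$ is much cheaper. A $(2,1)$-approximation can be computed combinatorially in $\tO(n^2)$ time \cite{BK07,BK10}. The FMM-based $(2,0)$-approximations of \cite{DFK24,SY24} take $O(n^{2.032})$ time, and recent progress on FMM brings this to $n^{2+o(1)}$ (see \cite{SS26}). Saha and Ye also studied the range $1<\alpha<2$. There, an additive term $\beta\ge2$ avoids the reduction from BMM, but their running times stay superquadratic.

\begin{center}
\emph{How much does an additive term help when the stretch is below $2$?}
\end{center}

\subsection{Our Contributions}

We answer these questions for combinatorial algorithms. Our lower bounds assume the Combinatorial $K$-Clique Hypothesis, which states that no combinatorial algorithm detects a $K$-clique in an $N$-vertex graph in time $O(N^{K-\eps})$ (Hypothesis~\ref{hyp:clique}). To our knowledge, they are the first superquadratic lower bounds for undirected APSP with additive error $2$ or more.

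\subsubsection{A Tight Bound for Additive Error 2 (Section \ref{sec:hardness})}

Our main result is that both terms in the running time of Dor, Halperin and Zwick are optimal.

\begin{theorem}
\label{thm:plus-two}
Assume the Combinatorial $5$-Clique Hypothesis, and fix $\mu\in(0,1]$ and $\eps>0$. No combinatorial algorithm computes a $+2$ approximation of APSP on graphs with $n$ vertices and at most $m=n^{1+\mu}$ edges in time
\[
O\left(n^{-\eps}\cdot\min\left(n^{3/2}m^{1/2},\,n^{7/3}\right)\right).
\]
The same holds for $(\alpha,\beta)$-approximation whenever $4\alpha+\beta<8$.
\end{theorem}

The bound carries over to problems that contain this one. For example, it shows that the exponent $7/3$ is optimal for the decremental $(1+\eps,2)$-approximation of Koveshi, Roditty and Sapir \cite{KRS26} when $\eps<1/2$, among combinatorial algorithms with polylogarithmic query time. Here the total time includes initialization.

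\subsubsection{Larger Additive Errors (Section \ref{sec:hardness})}

The same reduction rules out almost quadratic time for every constant error.

\begin{theorem}
\label{thm:plus-k}
Fix an integer $k\ge1$ and $\eps>0$, and assume the Combinatorial $(2k+3)$-Clique Hypothesis. No combinatorial algorithm computes a $+2k$ approximation of APSP in time
\[
O\left(n^{2+\frac{1}{2^{k+1}-1}-\eps}\right).
\]
The same holds for $(\alpha,2k)$-approximation whenever $\alpha<1+\frac{1}{k+1}$.
\end{theorem}

Table~\ref{tbl:additive} compares these bounds with known algorithms. The $+2$ algorithm of \cite{JKSV26} and the three listed algorithms of \cite{SY24} are faster than our lower bounds. Under the hypothesis, their use of FMM is therefore necessary. The same comparison shows that the word ``combinatorial'' cannot be dropped from the theorems as stated.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.2}
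\begin{tabular}{|c|c|c|c|c|}
\hline
& \multicolumn{2}{c|}{Combinatorial $+\beta$} & \multicolumn{2}{c|}{With FMM}\\
\hline
$\beta$ & Upper bound \cite{DHZ00} & Lower bound (this work) & $+\beta$ \cite{JKSV26} & $(1+\eps,\beta)$ \cite{SY24}\\
\hline
$2$ & $7/3$ & $7/3$ & $2.2255$ & $2.152$\\
$4$ & $11/5$ & $15/7>2.142$ & $2.1462$ & $2.094$\\
$6$ & $17/8$ & $31/15>2.066$ & $2.1026$ & $2.058$\\
\hline
\end{tabular}
\caption{Exponents of $n$ for dense graphs. The previous lower bound was $2$ in every row. Our lower bounds also hold for $(1+\eps,\beta)$-approximation with small $\eps$. The FMM exponents are quoted as published and predate \cite{Ope26}.}
\label{tbl:additive}
\end{table}

For $k\ge2$ we do not determine the exact exponent of purely additive approximation. A gap remains between our $2+1/(2^{k+1}-1)$ and the $2+1/(3k-1)$ of \cite{DHZ00}.

\subsubsection{\texorpdfstring{$(\alpha,\beta)$}{(alpha, beta)}-Approximations (Sections \ref{sec:algorithm} and \ref{sec:alpha-beta})}

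Once some multiplicative error is allowed, the exponential decay in Theorem~\ref{thm:plus-k} is the true behavior.

\begin{theorem}
\label{thm:alpha-beta}
Fix $1\le\alpha<2$ and $\beta\ge2$, and let $\kappa=\beta/(2-\alpha)$.
\begin{enumerate}
\item Assume the Combinatorial $K$-Clique Hypothesis for all $K$. No combinatorial algorithm computes an $(\alpha,\beta)$-approximation of APSP in time $O\big(n^{2+2^{-\kappa}}\big)$.
\item For every $\alpha_0\in(1,2)$ there is a constant $c>0$, depending only on $\alpha_0$, such that if $\alpha\ge\alpha_0$, then a combinatorial algorithm computes an $(\alpha,\beta)$-approximation of APSP in time $\tO\big(n^{2+2^{-c\kappa}}\big)$.
\end{enumerate}
\end{theorem}

Together with the $(2,1)$-approximation of \cite{BK07,BK10}, this gives a sharp threshold. Under the hypothesis, for constants $\alpha\ge1$ and $\beta\ge1$, a combinatorial $(\alpha,\beta)$-approximation in time $n^{2+o(1)}$ exists if and only if $\alpha\ge2$.

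\subsection{Other Related Work}

Our reduction builds a layered graph whose vertices are tuples of vertices of the clique instance. This device is due to Lincoln, Vassilevska Williams and Williams \cite{LVW18}, who used it for cycle problems and exact shortest paths in sparse graphs. See \cite{FKZ23} for a general theory of such clique embeddings.

The closest work to ours is by Dalirrooyfard, Jin, Vassilevska Williams and Wein \cite{DJVW22}. They used layered graphs of tuples to prove hardness of approximating the distances of $O(n)$ given pairs. From a $K$-clique instance on $N$ vertices they obtain a graph with $n=O(N^{a})$ vertices in which distance $K$ must be told apart from distance $4(a+1)-K$. The lower bound $N^K$ exceeds $n^2$ only if $K\ge2a+1$, and then the two distances differ by at most $2$. Their reduction therefore does not apply to all-pairs approximation with additive error $2$. Our new ingredient is a way to make one path test for a clique several times while keeping $n^2$ polynomially smaller than $N^K$.

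Exponents of the form $1/(2^{k}-1)$ also occur in the size of the emulators of Thorup and Zwick \cite{TZ06} and in the space lower bounds of Abboud, Bodwin and Pettie \cite{ABP18}. Space bounds cannot exceed $\tO(n^2)$, so they do not give superquadratic time bounds. In \emph{directed} unweighted graphs, constant additive error is known to be as hard as exact APSP \cite{CVX21}.

Roditty \cite{Rod23}, Gupta \cite{Gup25}, and Gupta and Shandilya \cite{GS26} gave faster $2$-approximations for pairs that are not too close. Our algorithm in Section~\ref{sec:algorithm} combines the repeated Dijkstra searches of \cite{DHZ00} with thresholds that are squared from one level to the next, as in \cite{TZ06,Gup25}.

\section{Preliminaries}
\label{sec:prelim}

We write $\delta(u,v)$ for the distance in the graph $G$ under discussion, and $\delta_F(u,v)$ for the distance in another, possibly weighted, graph $F$. Disconnected vertices are at distance $\infty$. The notation $\tO$ hides polylogarithmic factors. We work in the word RAM model with words of logarithmic size.

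\begin{hypothesis}[Combinatorial $K$-Clique Hypothesis; see \cite{ABV18,LVW18,DJVW22}]
\label{hyp:clique}
Let $K\ge3$ be a constant. For every $\eps>0$, no combinatorial algorithm, deterministic or randomized, decides in time $O(N^{K-\eps})$ whether an $N$-vertex graph contains a $K$-clique.
\end{hypothesis}

As usual, ``combinatorial'' is an informal term. The formal content of our lower bounds is the reduction in Theorem~\ref{thm:reduction}. It applies to an arbitrary algorithm, and it does nothing beyond listing tuples, testing adjacencies and comparing numbers.

Several hypotheses of fine-grained complexity were refuted in 2026, among them the APSP, 3SUM and hyperclique hypotheses \cite{AV26,Fis26}. We use none of these. As far as we know, combinatorial clique algorithms still save only subpolynomial factors over brute force. The best bound we know of for $K=3$ is $N^3/2^{\Omega(\sqrt{\log N})}$ \cite{CLW26}.

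The next three lemmas are needed only for our upper bounds.

\begin{lemma}[Greedy hitting set; see \cite{ACIM99,SY24}]
\label{lem:hitting}
Given at most $n$ subsets of an $n$-element universe, each of size $s$, a set of size $\tO(n/s)$ that meets all of them can be found deterministically in time $\tO(ns)$.
\end{lemma}

\begin{lemma}[\cite{DHZ00} and \cite{BK07,BK10}]
\label{lem:known}
There are combinatorial algorithms that compute a $+2$ approximation of APSP in time $\tO(n^{7/3})$, and a $(2,1)$-approximation of APSP in time $\tO(n^2)$.
\end{lemma}

\begin{lemma}[\cite{DHZ00}]
\label{lem:spanner}
A subgraph $F$ of $G$ with $\tO(n^{3/2})$ edges and $\delta_F(u,v)\le\delta(u,v)+2$ for all $u,v$ can be found by a deterministic combinatorial algorithm in time $\tO(n^2)$.
\end{lemma}

\begin{proof}
We recall the construction. Keep every edge that has an endpoint of degree less than $\sqrt n$. For each power of two $d\in[\sqrt n/2,n]$, use Lemma~\ref{lem:hitting} to find a set $C_d$ of size $\tO(n/d)$ that contains a neighbor of every vertex of degree at least $d$. Let $G_d$ consist of the $O(nd)$ edges that have an endpoint of degree less than $2d$. Keep a breadth-first tree of $G_d$ from each vertex of $C_d$. The bounds on size and time follow.

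Let $w$ be a vertex of maximum degree on a shortest path $P$. If $\deg(w)<\sqrt n$, then all of $P$ is kept. Otherwise $d\le\deg(w)<2d$ for one of the above $d$. Then $G_d$ contains $P$ and an edge from $w$ to some $c\in C_d$, so the tree of $c$ joins the endpoints of $P$ with error at most $2$.
\end{proof}

\section{Hardness of Additive Approximation}
\label{sec:hardness}

All of our lower bounds follow from one reduction.

\begin{theorem}
\label{thm:reduction}
Fix an integer $L\ge1$ and reals $\alpha\ge1$, $\beta\ge0$ and $\mu\in(0,1]$ with $2L\alpha+\beta<4L$. Let
\[
\gamma=\min\left(\frac{\mu}{2^{L-1}},\ \frac{1}{2^L-1}\right),
\]
and let $0<\eps\le\gamma$. Suppose that an algorithm $\mathcal A$ computes an $(\alpha,\beta)$-approximation of APSP in time $O(n^{2+\gamma-\eps})$ on bipartite graphs with $n$ vertices and at most $n^{1+\mu}$ edges. Then Algorithm~\ref{alg:clique} decides whether an $N$-vertex graph contains a $(2L+1)$-clique in time $\tO(N^{2L+1-\eps})$. It is combinatorial if $\mathcal A$ is.
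\end{theorem}

\paragraph{High Level Overview}

Consider first the classical reduction from triangle detection in a graph $H$. It has three layers, holding vertices $x$, $z$ and $y$ of $H$. A path $x,z,y$ verifies two edges of a triangle. The third edge $xy$ is verified by the reduction itself, when it scans the table of estimates. This last test cannot be cheated, however large the error is. The tests made by the path can be cheated. By crossing one set of edges three times (forward, back, and forward again), a path replaces $x$ with an unrelated vertex at an extra cost of only $2$.

We make the path perform $L$ nested tests, each of which certifies a clique on its own. Each test uses two sets of edges, one on the way to the middle layer and one on the way out. If there is no clique, the path must cheat in every test, and its length grows from $2L$ to $4L$.

The difficulty is that an inner test must remain valid when the outer tests are cheated. Cheating in an outer test corrupts some entries of the tuples at the two ends of the path. The inner test therefore \emph{chooses those entries again} and carries the new choices across the middle. To keep the layers small, it makes room by discarding further entries of the end tuples, which the next test must in turn choose again. The number of bits that a test discards doubles from one test to the next. This is the source of the exponent $1/(2^L-1)$.

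\subsection{Warm-Up: \texorpdfstring{$\beta=2$}{beta = 2}}

We first describe the case $L=2$ for dense graphs. Let $H$ have $N=t^2$ vertices, and split them into $t$ blocks of size $t$. We look for a $5$-clique $\{x,x',z,y',y\}$. Try all $t^3$ choices of blocks for $x',z,y'$, and let $x,y$ range over all of $H$. For each choice, build a graph with five layers, whose vertices are the cliques of the following forms:
\[
(x,x')\ \overset{\text{outer}}{\longleftrightarrow}\ (x,z)\ \overset{\text{inner}}{\longleftrightarrow}\ (x',z,y')\ \overset{\text{inner}}{\longleftrightarrow}\ (z,y)\ \overset{\text{outer}}{\longleftrightarrow}\ (y',y).
\]
Two tuples in consecutive layers are adjacent if they agree on their common entry and together form a clique. Every layer has at most $t^3$ vertices, so $n=O(t^3)$.

We examine the pairs $u=(x,x')$ and $v=(y',y)$ that together form a $4$-clique. A $5$-clique within the chosen blocks gives such a pair at distance $4$. Conversely, suppose that such a pair is joined by a path of length at most $7$. The path crosses each of the four edge sets an odd number of times, so it crosses at least three of them exactly once. There are two cases.

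\begin{enumerate}
\item \emph{Both outer sets are crossed once.} The entry $z$ is the same throughout the three inner layers. It is adjacent to $x,x',y',y$, which gives a $5$-clique.
\item \emph{Both inner sets are crossed once.} The entry $x$ is unchanged until the path reaches the middle layer, and $y$ is unchanged after the path leaves it. The middle vertex of the path is thus a triangle whose three vertices are adjacent to both $x$ and $y$. Since $x$ and $y$ are adjacent, we again get a $5$-clique. It need not contain the $x'$ and $y'$ of $u$ and $v$.
\end{enumerate}

A $+2$ approximation tells distance $4$ from distance $8$. If it takes time $O(n^{7/3-\eps})$ with $\eps\le1/3$, then we detect a $5$-clique in time $O(t^3\cdot t^{7-3\eps})=O(N^{5-3\eps/2})$.

\subsection{General Case}

\paragraph{Construction}

Let $H$ be a graph on $N$ vertices, without self-loops. We index the vertices of a $(2L+1)$-clique by $j\in\{-L,\dots,L\}$. Let $q=2^{L-1}$, and let $t$ be a positive integer with $t^q\le N$. Define the weights
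\[
w_0=1,\qquad w_j=w_{-j}=2^{j-1}\quad\text{for }1\le j<L.
\]
Suppose we are given sets $V_j\subseteq V(H)$ with $|V_j|\le t^{w_j}$ for $|j|<L$. Let $V_{-L}=V_L=V(H)$.

\begin{definition}
Let $I\subseteq\{-L,\dots,L\}$. An \textbf{$I$-clique} is a tuple $x=(x_j)_{j\in I}$ with $x_j\in V_j$ whose entries are pairwise adjacent in $H$. We write $x|_{I'}$ for its restriction to $I'\subseteq I$. A \textbf{full clique} is a $\{-L,\dots,L\}$-clique.
\end{definition}

The entries of a full clique are distinct, so they form a $(2L+1)$-clique of $H$. Write $-I=\{-j:j\in I\}$, and for $0\le p\le L$ define
\[
J_p=\{-L,\dots,p-1\},\qquad I_p=J_p\setminus\{-p\}.
\]
Equivalently,
\begin{equation}
\label{eq:index}
I_p=\{j:-L\le j<-p\}\ \cup\ \{j:|j|<p\}.
\end{equation}
In particular $I_0=\{-L,\dots,-1\}$ and $I_L=-I_L$. For $p\ge1$ we have $I_{p-1}\cup I_p=J_p$.

Let $A_p$ be the set of $I_p$-cliques and $B_p$ the set of $(-I_p)$-cliques. The graph $G$ has the $2L+1$ layers
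\[
A_0,\ A_1,\ \dots,\ A_{L-1},\ A_L=B_L,\ B_{L-1},\ \dots,\ B_1,\ B_0 .
\]
For each $1\le p\le L$ it has two sets of edges.
\begin{enumerate}
\item For every $J_p$-clique $x$, the set $E_p^-$ has an edge between $x|_{I_{p-1}}\in A_{p-1}$ and $x|_{I_p}\in A_p$.
\item For every $(-J_p)$-clique $y$, the set $E_p^+$ has an edge between $y|_{-I_{p-1}}\in B_{p-1}$ and $y|_{-I_p}\in B_p$.
\end{enumerate}
All edges join consecutive layers, so $G$ is bipartite. The two endpoints of an edge agree on every index that they share. We call $u\in A_0$ and $v\in B_0$ \textbf{compatible} if every entry of $u$ is adjacent in $H$ to every entry of $v$.

\begin{lemma}
\label{lem:size}
Let $n_0=Nt^{q-1}$. The graph $G$ has at most $(2L+1)n_0$ vertices and at most $2Ln_0t^q$ edges. Given the adjacency matrix of $H$, we can build $G$ and list all compatible pairs in time $O(n_0^2)$.
\end{lemma}

\begin{proof}
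For $0\le p\le L$ we have $\sum_{|j|<p}w_j=2^p-1$, and for $0\le p<L$ we have $\sum_{p<j<L}w_j=q-2^p$. By \eqref{eq:index}, for $p<L$ the number of tuples indexed by $I_p$ is at most
\[
N\cdot t^{q-2^p}\cdot t^{2^p-1}=n_0 .
\]
The number of tuples indexed by $I_L$ is at most $t^{2q-1}\le n_0$, since $t^q\le N$.

For $p\ge1$ we have $J_p=I_p\cup\{-p\}$. So the number of tuples indexed by $J_p$ is at most $n_0t^{w_p}\le n_0t^q$ if $p<L$, and at most $Nt^{2q-1}=n_0t^q$ if $p=L$. The same bounds hold for $-I_p$ and $-J_p$.

We list all these tuples and all pairs in $A_0\times B_0$, and test each in constant time. As $t^q\le N\le n_0$, this takes time $O(n_0^2)$.
\end{proof}

The following lemma is the heart of the reduction.

\begin{lemma}
\label{lem:gap}
If there is a full clique, then some compatible pair is at distance $2L$ in $G$. If there is no full clique, then every compatible pair is at distance at least $4L$.
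\end{lemma}

\begin{proof}
Let $z$ be a full clique. Its restrictions to $I_0,\dots,I_L=-I_L,\dots,-I_0$ form a path of length $2L$ with compatible endpoints. No path from $A_0$ to $B_0$ is shorter.

Now let $u\in A_0$ and $v\in B_0$ be compatible, and let $P$ be a path from $u$ to $v$ with fewer than $4L$ edges. We find a full clique. Each of the $2L$ sets $E_p^{\pm}$ is the set of all edges across a cut that separates $u$ from $v$. So $P$ uses an odd number of edges from each of them. By averaging, there is a $p$ such that $P$ uses at most three edges of $E_p^-\cup E_p^+$. For this $p$, the path uses exactly one edge $e^-\in E_p^-$ and exactly one edge $e^+\in E_p^+$.

Divide the vertices of $G$ into three groups:
\[
\mathcal L=\bigcup_{h<p}A_h,\qquad \mathcal M=\bigcup_{h\ge p}(A_h\cup B_h),\qquad \mathcal R=\bigcup_{h<p}B_h .
\]
The only edges between different groups are $E_p^-$, which joins $\mathcal L$ to $\mathcal M$, and $E_p^+$, which joins $\mathcal M$ to $\mathcal R$. Hence $P$ consists of a path inside $\mathcal L$, the edge $e^-$, a path inside $\mathcal M$, the edge $e^+$, and a path inside $\mathcal R$. Any of the three paths may be a single vertex.

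Let $x$ be the $J_p$-clique that defines $e^-$, and $y$ the $(-J_p)$-clique that defines $e^+$. An entry cannot change along a path if its index is present in every layer that the path visits. Using \eqref{eq:index}, we obtain three facts.
\begin{enumerate}
\item Every index $j\le-p$ is present in all layers of $\mathcal L$. So $x_j=u_j$ for $j\le-p$.
\item Every index $j$ with $|j|<p$ is present in all layers of $\mathcal M$. So $x_j=y_j$ for $|j|<p$.
\item Every index $j\ge p$ is present in all layers of $\mathcal R$. So $y_j=v_j$ for $j\ge p$.
\end{enumerate}
The sets $J_p$ and $-J_p$ cover $\{-L,\dots,L\}$, and their intersection is $\{j:|j|<p\}$. By the second fact, there is a tuple $z$ indexed by $\{-L,\dots,L\}$ that extends both $x$ and $y$.

Let $i<j$ be two indices. If $j<p$, then both lie in $J_p$, and $z_i,z_j$ are adjacent because $x$ is a clique. If $i>-p$, then both lie in $-J_p$, and $z_i,z_j$ are adjacent because $y$ is a clique. Otherwise $i\le-p$ and $j\ge p$. Then $z_i=u_i$ and $z_j=v_j$, and these are adjacent because $u,v$ are compatible. So $z$ is a full clique.
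\end{proof}

\paragraph{Algorithm}

The reduction splits $H$ into blocks, in the manner of \cite{VW10}, and runs $\mathcal A$ once for every choice of blocks.

\begin{algorithm}[ht]
\DontPrintSemicolon
\SetKwInOut{Input}{Input}\SetKwInOut{Output}{Output}
\Input{Graph $H$ on $N$ vertices; algorithm $\mathcal A$ as in Theorem~\ref{thm:reduction}}
\Output{Whether $H$ contains a $(2L+1)$-clique}
\BlankLine
$\tau\gets\gamma/(1-(q-1)\gamma)$, \ $t\gets\lfloor N^{\tau}\rfloor$, \ $n_0\gets Nt^{q-1}$, \ $n\gets(2L+1)n_0$\;
For each $|j|<L$, partition $V(H)$ into $\lceil N/t^{w_j}\rceil$ blocks of size at most $t^{w_j}$\;
\ForEach{choice of one block $V_j$ from each of these partitions}{
Build $G$, and add isolated vertices until it has $n$ vertices\;
$\hd\gets\mathcal A(G)$\;
\lIf{$\hd(u,v)<4L$ for some compatible pair $u,v$}{\Return yes}
}
\Return no\;
\caption{$\textsc{CliqueViaAPSP}(H)$}
\label{alg:clique}
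\end{algorithm}

We now prove Theorem~\ref{thm:reduction}.

\paragraph{Correctness}

\begin{proof}
We first check the parameters. From $\gamma\le1/(2q-1)$ we get $1-(q-1)\gamma\ge q\gamma>0$. Hence $0<\tau\le1/q$, so $t\ge1$ and $t^q\le N$, as the construction requires. Moreover,
\begin{equation}
\label{eq:t}
\frac{n_0^{\gamma}}{t}=\frac{N^{\gamma}}{t^{1-(q-1)\gamma}}=\left(\frac{N^{\tau}}{t}\right)^{1-(q-1)\gamma}\in[1,2].
\end{equation}
By Lemma~\ref{lem:size}, \eqref{eq:t} and $q\gamma\le\mu$, the number of edges of $G$ is at most
\[
2Ln_0t^q\le2Ln_0^{1+q\gamma}\le n^{1+\mu}.
\]
So $G$ is a valid input for $\mathcal A$.

If $H$ has a $(2L+1)$-clique, then it is a full clique for some choice of blocks. For that choice, Lemma~\ref{lem:gap} gives a compatible pair with $\hd(u,v)\le2L\alpha+\beta<4L$. If $H$ has no such clique, then for every choice of blocks and every compatible pair we have $\hd(u,v)\ge\delta(u,v)\ge4L$.

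If $\mathcal A$ is randomized and succeeds with probability at least $2/3$, we repeat each call $O(\log N)$ times and take the median of each estimate. The valid estimates for a pair form an interval, and there are polynomially many calls. So with high probability all medians are valid.
\end{proof}

\paragraph{Time Complexity}

\begin{proof}
Since $t^{w_j}\le N$, the $j$-th partition has at most $2N/t^{w_j}$ blocks. There are $2L-1$ partitions, and their weights sum to $2q-1$. Using $n_0^2t=N^2t^{2q-1}$ and \eqref{eq:t}, the number of iterations is at most
\[
\frac{(2N)^{2L-1}}{t^{2q-1}}=O\left(\frac{N^{2L+1}}{n_0^2\,t}\right)=O\left(\frac{N^{2L+1}}{n_0^{2+\gamma}}\right).
\]
By Lemma~\ref{lem:size} and $\eps\le\gamma$, each iteration takes time $\tO(n_0^{2+\gamma-\eps})$. The total is $\tO(N^{2L+1}n_0^{-\eps})$, which is $\tO(N^{2L+1-\eps})$ because $n_0\ge N$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:plus-two} and \ref{thm:plus-k}]
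Decreasing $\eps$ only weakens the assumed time bound, so we may take $\eps\le\gamma$ in each case.

For Theorem~\ref{thm:plus-two}, apply Theorem~\ref{thm:reduction} with $L=2$. The condition on the approximation is $4\alpha+\beta<8$, which $(1,2)$ satisfies. For $m=n^{1+\mu}$ we have $n^{2+\gamma}=\min(n^{3/2}m^{1/2},n^{7/3})$.

For Theorem~\ref{thm:plus-k}, take $L=k+1$ and $\mu=1$, so that $\gamma=1/(2^{k+1}-1)$. The condition $2L\alpha+2k<4L$ is equivalent to $\alpha<1+1/(k+1)$.
\end{proof}

\section{A Near-Additive Approximation Algorithm}
\label{sec:algorithm}

In this section we give the algorithm behind the upper bound of Theorem~\ref{thm:alpha-beta}. Its additive error is linear in the number of levels $h$, while its exponent approaches $2$ exponentially fast in $h$.

\begin{theorem}
\label{thm:near-additive}
Let $R,h\ge1$ be integers. Algorithm~\ref{alg:near-additive} is deterministic and combinatorial, and computes a $(1+2/R,\ 16Rh)$-approximation of APSP in time $\tO\big(h\,n^{2+2^{-h}}\big)$.
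\end{theorem}

\paragraph{High Level Overview}

We use source sets $D_i$ of size about $n/s_i$, where $s_{i+1}\approx s_i^2$. We process the sparsest set first. A source in $D_i$ searches an auxiliary graph with about $ns_i$ edges. This graph approximates, with stretch $1+2/R$ and additive error $2$, every shortest path that stays far from $D_{i+1}$. If a path comes close to some vertex of $D_{i+1}$, we reuse the estimate computed from that vertex in the previous round. Each round makes at most one such detour, so it adds only $O(R)$ to the error.

\paragraph{Algorithm}

We treat each connected component separately, so assume that $G=(V,E)$ is connected and $n\ge2$. Let $s_0=1$ and $s_i=\big\lceil n^{2^{i-1-h}}\big\rceil$ for $1\le i\le h$. Then $s_1=O(n^{2^{-h}})$, $s_h=\lceil\sqrt n\rceil$, and $s_{i+1}\le s_i^2$ for $1\le i<h$.

Let $Q_i(w)$ be the first $s_i$ vertices reached by a breadth-first search from $w$, including $w$. Let $D_i$ be a hitting set for the sets $Q_i(w)$, given by Lemma~\ref{lem:hitting}. Note that $D_0=V$. Let $p_i(w)$ be a vertex of $D_i$ nearest to $w$, and let $r_i(w)=\delta(w,p_i(w))$. Since $Q_i(w)$ contains a vertex of $D_i$, the following properties hold.
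\begin{enumerate}[label=(P\arabic*)]
\item If $\delta(w,x)<r_i(w)$, then $x\in Q_i(w)$.
\item If $\deg(w)\ge s_i$, then $r_i(w)\le1$.
\end{enumerate}

For $0\le i<h$, let $F_i$ be the weighted undirected graph on $V$ with the following edges. The weight of each edge is the distance in $G$ between its endpoints.
\begin{enumerate}
\item Every edge of $G$ that has an endpoint of degree less than $s_i$.
\item The edges $(w,p_i(w))$ and $(w,p_{i+1}(w))$, for all $w\in V$.
\item The edges $(c,x)$, for all $c\in D_i$ and $x\in Q_{i+1}(c)$.
\end{enumerate}
Let $F_h$ be the subgraph given by Lemma~\ref{lem:spanner}.

\begin{algorithm}[ht]
\DontPrintSemicolon
\SetKwInOut{Input}{Input}\SetKwInOut{Output}{Output}
\Input{Connected graph $G=(V,E)$; number of levels $h$}
\Output{Estimate $\hd$ with $\delta\le\hd\le(1+2/R)\,\delta+16Rh$ for every integer $R\ge1$}
\BlankLine
Compute $D_i$ and $F_i$ for $0\le i\le h$, and set all estimates to $\infty$\;
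\For{$i=h,h-1,\dots,0$}{
\ForEach{$u\in D_i$}{
Run Dijkstra's algorithm from $u$ on $F_i$ together with the edges $(u,x)$, $x\in V$, of weight $\hd(u,x)$\;
For each $v\in V$, set $\hd(u,v)$ and $\hd(v,u)$ to the distance found\;
}
}
\caption{$\textsc{NearAdditiveAPSP}(G,h)$}
\label{alg:near-additive}
\end{algorithm}

Write $\lambda=1+2/R$. We first analyze paths that stay far from $D_{i+1}$.

\begin{lemma}
\label{lem:far}
Let $0\le i<h$, and let $P$ be a shortest path from $a$ to $b$ in $G$. If $r_{i+1}(w)>R+2$ for every vertex $w\ne b$ of $P$, then $\delta_{F_i}(a,b)\le\lambda\,\delta(a,b)+2$.
\end{lemma}

\begin{proof}
We walk from $a$ to $b$ in $F_i$. Suppose that we are at a vertex $w\ne b$ of $P$. If $\deg(w)<s_i$, we take the next edge of $P$, which belongs to $F_i$.

Otherwise let $c=p_i(w)$, so that $\delta(w,c)\le1$ by (P2). Let $w'$ be the vertex that lies $\min(R,\delta(w,b))$ steps further along $P$. Then
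\[
\delta(c,w')\le R+1<r_{i+1}(w)-1\le r_{i+1}(c).
\]
By (P1), $w'\in Q_{i+1}(c)$. So we can jump from $w$ to $w'$ through $c$ at cost at most $\delta(w,w')+2$.

Every jump except possibly the last advances $R$ steps along $P$. There are therefore at most $\delta(a,b)/R+1$ jumps, and each adds at most $2$ to the length.
\end{proof}

We now prove Theorem~\ref{thm:near-additive}.

\paragraph{Correctness}

\begin{proof}
Every finite estimate is the length of a walk in $G$, so $\hd\ge\delta$. Estimates never increase. Let $e_i=2+(h-i)(2R+12)$. We show by downward induction on $i$ that, after round $i$,
\[
\hd(u,v)\le\lambda\,\delta(u,v)+e_i\qquad\text{for all }u\in D_i\text{ and }v\in V .
\]
For $i=h$ this follows from Lemma~\ref{lem:spanner}.

Let $i<h$ and $u\in D_i$, and let $P$ be a shortest path from $v$ to $u$. If $r_{i+1}(w)>R+2$ for all $w\in P$, the claim follows from Lemma~\ref{lem:far}. Otherwise let $b$ be the first vertex of $P$, starting from $v$, with $r_{i+1}(b)\le R+2$. Let $c=p_{i+1}(b)\in D_{i+1}$. By induction and the symmetry of $\hd$, at the start of round $i$ we have
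\[
\hd(u,c)\le\lambda\big(\delta(u,b)+R+2\big)+e_{i+1}.
\]
The edge $(c,b)$ belongs to $F_i$ and has weight at most $R+2$. Lemma~\ref{lem:far} applies to the part of $P$ from $v$ to $b$. So the search from $u$ finds
\begin{align*}
\hd(u,v)&\le\lambda\big(\delta(u,b)+R+2\big)+e_{i+1}+(R+2)+\lambda\,\delta(b,v)+2\\
&=\lambda\,\delta(u,v)+e_{i+1}+2R+8+4/R\\
&\le\lambda\,\delta(u,v)+e_i .
\end{align*}
Finally, $D_0=V$ and $e_0=2+h(2R+12)\le16Rh$.
\end{proof}

\paragraph{Time Complexity}

\begin{proof}
The search that finds $Q_i(w)$ and the distances to its members reads at most $s_i$ adjacency lists. It reads at most $s_i$ entries from each list, because the entries of a list are distinct. It thus takes time $O(s_i^2)=O(n)$. The vertices $p_i(w)$ and the distances $r_i(w)$ are found by one breadth-first search from the set $D_i$. With Lemmas~\ref{lem:hitting} and~\ref{lem:spanner}, the first line of the algorithm takes time $\tO(hn^2)$.

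For $1\le i<h$, the graph $F_i$ has $O(ns_i+|D_i|s_{i+1})=\tO(ns_i)$ edges, since $s_{i+1}\le s_i^2$. The graph $F_h$ has $\tO(ns_h)$ edges. As $|D_i|=\tO(n/s_i)$, each round $i\ge1$ takes time $\tO(n^2)$. The graph $F_0$ has $O(ns_1)$ edges, so round $0$ takes time $\tO(n^2s_1)=\tO(n^{2+2^{-h}})$.
\end{proof}

\section{\texorpdfstring{$(\alpha,\beta)$}{(alpha, beta)}-Approximate APSP}
\label{sec:alpha-beta}

We now combine the two previous sections to prove Theorem~\ref{thm:alpha-beta}. Recall that $1\le\alpha<2$ and $\beta\ge2$, so $\kappa=\beta/(2-\alpha)\ge2$.

\paragraph{High Level Overview}

The parameter $\kappa$ is the distance at which $\alpha\delta+\beta$ equals $2\delta$. Well below this distance, a $(2,1)$-approximation is good enough. Above it, an $(\alpha,\beta)$-approximation has stretch less than $2$, and our reduction applies. Both bounds therefore use $\Theta(\kappa)$ levels.

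\paragraph{Lower Bound}

\begin{proof}
Let $L=\lfloor\kappa/2\rfloor+1$. Then $2L>\kappa$, which is equivalent to $2L\alpha+\beta<4L$. Apply Theorem~\ref{thm:reduction} with $\mu=1$. Since $\kappa\ge2$,
\[
\gamma=\frac{1}{2^L-1}>2^{-L}\ge2^{-\kappa/2-1}\ge2^{-\kappa}.
\]
A combinatorial algorithm with running time $O(n^{2+2^{-\kappa}})$ would satisfy the assumption of Theorem~\ref{thm:reduction} with $\eps=\gamma-2^{-\kappa}>0$. This would contradict the Combinatorial $(2L+1)$-Clique Hypothesis.
\end{proof}

\paragraph{Upper Bound}

\begin{proof}
Let $\eta=(\alpha_0-1)/2$, $R=\lceil2/\eta\rceil$ and $c=\eta/(64R)$. These depend only on $\alpha_0$. Let $h=\lfloor2c\kappa\rfloor$.

If $h=0$, then $c\kappa<1/2$ and $2^{-c\kappa}>1/3$. In this case the $+2$ approximation of Lemma~\ref{lem:known} is fast enough, and it is accurate enough because $\beta\ge2$.

If $h\ge1$, then $h\ge c\kappa$. We run Algorithm~\ref{alg:near-additive} and the $(2,1)$-approximation of Lemma~\ref{lem:known}, and keep the smaller estimate for each pair. This takes time $\tO(n^{2+2^{-c\kappa}})$. Consider a pair at finite distance $d$. If $d\le\kappa/2$, the second algorithm returns at most
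\[
2d+1=\alpha d+(2-\alpha)d+1\le\alpha d+\beta/2+1\le\alpha d+\beta .
\]
If $d>\kappa/2$, then $16Rh\le32Rc\kappa=\eta\kappa/2<\eta d$. By Theorem~\ref{thm:near-additive}, the first algorithm returns at most
\[
(1+2/R)\,d+16Rh\le(1+2\eta)\,d=\alpha_0d\le\alpha d+\beta. \qedhere
\]
\end{proof}

\end{document}
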